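\documentclass[a4paper,10pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{intro-rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\Qpb}{\overline{\mathbf{Q}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\kk}{\Bbbk}
\newcommand{\Fil}{\mathrm{Fil}}
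\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\DdR}{D_{\mathrm{dR}}}

\begin{document}

\title[Rigidity of elliptic curves in nearly ordinary families]
{On the rigidity of elliptic curves in nearly ordinary families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Calegari and Mazur conjectured that, over a number field that is not totally real, a nearly ordinary Galois representation deforms in a classical weight direction only if it is dihedral or comes from base change. For every such field and every prime $p$, we construct infinitely many elliptic curves with no first-order deformation of nonzero parallel weight. If the field contains an imaginary quadratic field of class number one in which $p$ splits, we exclude every rational weight direction, and so prove the conjecture for infinitely many elliptic curves.
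\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Fix a prime $p$ and a number field $F$ of signature $(r_1,r_2)$. Let $E/F$ be an elliptic curve with potentially multiplicative reduction at all places above $p$, so that
\[
\rho_E:G_F\longrightarrow\mathrm{Aut}(V_pE)\simeq\mathbf{GL}_2(\bQ_p)
\]
is nearly ordinary. A nearly ordinary first-order deformation $c$ of $\rho_E$ with fixed determinant has a \emph{weight}
\[
k(c)=(k_\iota)_{\iota:F\hookrightarrow\Qpb}\in\Qpb^{\,[F:\bQ]},
\]
which records the derivative of its Hodge--Tate weights. The weight is \emph{parallel} if all the $k_\iota$ are equal. The deformation is \emph{infinitesimally classical} if $k(c)$ is nonzero and proportional to a vector with rational entries.

If $F$ is totally real and $E$ is modular, then Hida's theory \cite{Hid} provides deformations of every weight, and they lie in a family with a dense set of classical points. If $F$ has a complex place, the deformations still form a space of dimension at least $r_1+r_2$, but they are expected to point in irrational directions. For $F/\bQ$ Galois and $p$ totally split, Calegari and Mazur \cite[Conj.~1.3]{CM} conjectured that an irreducible two-dimensional representation has an infinitesimally classical deformation only if it is dihedral or has a twist that descends to a field with a real place. In particular, a Hida family over an imaginary quadratic field should contain only finitely many classical forms of bounded level, unless it has CM or comes from $\bQ$.

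For Artin representations, Calegari and Mazur studied this question under a strengthening of Leopoldt's conjecture. Over imaginary quadratic fields they also lifted residual representations to families of non-parallel weight, but that construction does not produce a geometric point. For families through a cohomological cusp form, they gave one example, with $F=\bQ(\sqrt{-2})$ and $p=3$. Serban \cite{Ser} completed the proof for that example and found a few others by computer. Such computations treat one field, one prime and one level at a time. Moreover, no computation to finite precision can show that a direction is irrational. We know of no earlier infinite family of elliptic curves for which the parallel direction has been excluded, and of no elliptic curve for which all rational directions have been.

Our first result shows that the predicted rigidity occurs over every field with a complex place, and at every prime.

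\begin{mainthm}\label{A}
Let $F$ be a number field that is not totally real, and let $p$ be any prime. There are infinitely many elliptic curves $E/F$, with distinct $j$-invariants and potentially multiplicative reduction above $p$, such that no nearly ordinary first-order deformation of $\rho_E$ has nonzero parallel weight.
\end{mainthm}

Bianchi cusp forms have parallel weight, so the next result gives the expected finiteness of classical points. The terms used in it are defined in \S\ref{sec:families}.

\begin{mainthm}\label{B}
Let $F$ be any imaginary quadratic field and let $p\geq 7$. The curves in Theorem~\ref{A} can be chosen so that $\bar\rho_E$ is absolutely irreducible and, for every $m\geq1$, each irreducible component through $\rho_E$ of the nearly ordinary deformation space has only finitely many points of parallel weight and level $p^m$.
\end{mainthm}

To treat all rational directions we need an exact formula. Let $K$ be an imaginary quadratic field of class number one and discriminant $D$, and let $j_K=j(\cO_K)\in\bZ$. Let
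\[
f_K=q+\sum_{n\geq2}a_nq^n\in\bQ[[q]]
\]
be the meromorphic modular form of weight $4$ and level $1$ whose only poles are double poles at the points $\tau_0$ with $j(\tau_0)=j_K$, and for which $f_K(\tau)(\tau-\bar\tau_0)^2d\tau$ has no residue at $\tau_0$ (see Proposition~\ref{prop:explicit}). For example, $f_{\bQ(i)}=E_4\Delta/E_6^2$ and $f_{\bQ(\sqrt{-3})}=\Delta/E_4^2$. Define $q(t)\in t\bZ[[t]]$ by $j(q(t))=j_K+1/t$, put $a_1=1$, and set
\[
\gamma(t):=\sum_{n\geq1}\frac{a_n}{n^2}\,q(t)^n=t+\cdots\in\bQ[[t]].
\]

\begin{mainthm}\label{C}
Assume that $p$ splits in $K$ and that $K\subset F$. There is an integer $M_0\geq1$ with the following property. If $t\in M_0\cO_F$ is nonzero and $E_t/F$ has $j$-invariant $j_K+1/t$, then the weight of every nearly ordinary first-order deformation of $\rho_{E_t}$ satisfies
\begin{equation}\label{eq:main}\tag{$*$}
\sum_{\iota:F\hookrightarrow\Qpb}\iota(\sqrt D)\,\gamma(\iota t)\,k_\iota=0.
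\end{equation}
Moreover:
\begin{enumerate}
\item If $F=K$ and $\rho_{E_t}$ has a deformation of nonzero parallel weight, then $t\in\bZ$.
\item Let $\alpha\in M_0\cO_F$ generate $F$, and let $t=\alpha p^n$. For all large $n$, the representation $\rho_{E_t}$ has no infinitesimally classical deformation.
\end{enumerate}
\end{mainthm}

\begin{intro-rem}
For $F=K$, formula \eqref{eq:main} says that the family through $E_t$ leaves weight two in the direction $(\gamma(\bar t):\gamma(t))$. Part (1) says that this direction is parallel only when $E_t$ is a twist of a curve over $\bQ$.
\end{intro-rem}

\begin{intro-rem}
Our curves lie in thin families. We do not prove the conjecture of Calegari and Mazur for an arbitrary elliptic curve, and we make no claim about other representations.
\end{intro-rem}

\begin{intro-rem}
The forms $f_K$ are of the kind called \emph{magnetic} in \cite{LN,PZ}, where the divisibility properties of their coefficients are studied.
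\end{intro-rem}

The proofs use global duality. Let $W=\End^0(V_pE)$. A class in $H^1(F,W(1))$ that is trivial away from $p$ imposes a linear relation on the weights of deformations. This link between tangent directions and $p$-adic regulators appears in work of Hansen--Thorne \cite{HT}. It combines the local duality argument of Greenberg--Stevens \cite{GS} with the use of classes in $H^1(F,W(1))$ that goes back to Flach \cite{Fla}. The difficulty is to find such a class when $E$ does not come from a totally real field, and then to compute it at $p$.

We construct the class in a family. On the Legendre line with some CM points removed, there is a class $\xi$ whose residues are the complex multiplications at those points. It is an \'etale counterpart of the higher Chow cycles used by Mellit \cite{Mel} and Sreekantan \cite{Sre} to study higher Green's functions (see also \cite{BF}). At a point that is integral with respect to the CM points, and close to a cusp at finitely many places, $\xi$ is trivial away from $p$. Infinitely many such points exist as soon as $F$ has a complex place.

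Near a cusp, the relevant component of $\xi$ at $p$ is the Kummer class of a power series $u$. In Theorem~\ref{thm:ode} we show that
\[
\Bigl(q\frac{d}{dq}\Bigr)^2\log u
\]
is a nonzero meromorphic modular form of weight $4$. This is in the spirit of the formulas of \cite{BDP} for $p$-adic Abel--Jacobi maps. Theorem~\ref{A} then follows from Skolem's $p$-adic method and a study of the complex singularities of $\log u$. For Theorem~\ref{C}(2) we use the theorem of Bombieri and Andr\'e on values of $G$-functions.

\section{Preliminaries}

\subsection{Nearly ordinary deformations}\label{sec:no}

Let $E/F$ be as in the Introduction. Put $V=V_pE$, and let $W$ be the space of trace zero endomorphisms of $V$. It is self-dual under the trace pairing, and it depends only on $j(E)$.

Let $v$ be a finite place at which $j(E)$ is not integral. Over $F_v$, the curve $E$ is a quadratic twist of a Tate curve with parameter $q_v$, so $V$ has a distinguished $G_{F_v}$-stable line $V^+$. Let $W^0\subset W$ consist of the endomorphisms that preserve $V^+$. Let $\epsilon:W^0\to\bQ_p$ be the eigenvalue on $V^+$, and put $W^1=\ker\epsilon$. Then
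\[
W^1\simeq\bQ_p(1),\qquad W^0/W^1=\bQ_p,\qquad W/W^0\simeq\bQ_p(-1),
\]
and both consecutive extension classes are nonzero multiples of the Kummer class of $q_v$.

A \emph{nearly ordinary first-order deformation} of $\rho_E$, or simply a \emph{deformation}, is a class $c\in H^1(G_{F,S},W)\otimes\Qpb$, for some finite set of places $S$, whose restriction to each $v\mid p$ comes from $H^1(F_v,W^0)\otimes\Qpb$. The lift to $W^0$ is unique. Applying $\epsilon$ and local class field theory, we obtain a continuous homomorphism $\delta_v:F_v^\times\to\Qpb$. The weight of $c$ is defined by
\[
\delta_v(a)=\sum_{\iota\mid v}k_\iota\log_p(\iota a)\qquad\text{for }a\in\cO_{F_v}^\times,
\]
where the sum is over the embeddings inducing $v$. The restriction of $c$ to a finite extension $L/F$ is again a deformation, and its weight at $\iota:L\hookrightarrow\Qpb$ is $k_{\iota|_F}$.

\begin{lem}\label{lem:away}
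Let $v\nmid p$ be a finite place. If $j(E)$ is not integral at $v$, then $H^1(F_v,W(1))=0$. If $E$ has good reduction at $v$, then $H^1(F_v,W(1))$ has no nonzero unramified class.
\end{lem}

\begin{proof}
In the first case the inertia invariants of $W$ are $W^1\simeq\bQ_p(1)$. Hence $H^0(F_v,W)=H^0(F_v,W(1))=0$, and the claim follows from local duality and the Euler characteristic formula. In the second case the Frobenius eigenvalues on $W(1)$ have weight $-2$, so none of them is $1$.
\end{proof}

\begin{lem}\label{lem:wt0}
A deformation of weight zero is de Rham at every $v\mid p$.
\end{lem}

\begin{proof}
Since $\delta_v$ lifts to $H^1(F_v,W^0)\otimes\Qpb$, its cup product with $q_v$ vanishes, that is, $\delta_v(q_v)=0$. If $\delta_v$ also vanishes on units, then $\delta_v=0$. So $c$ comes locally from $H^1(F_v,\bQ_p(1))\otimes\Qpb$, all of whose classes are de Rham.
\end{proof}

\subsection{The Legendre family}

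Let $Y=\bP^1\smallsetminus\{0,1,\infty\}$ over $\bZ[1/2]$, with the elliptic curve
\[
A_\lambda:\ y^2=X(X-1)(X-\lambda),\qquad j(\lambda)=256\,\frac{(\lambda^2-\lambda+1)^3}{(\lambda^2-\lambda)^2}.
\]
We call $0,1,\infty$ the \emph{cusps}. Let $\bV$ be the rational $p$-adic Tate module of this family, and put
\[
\bS:=\End^0(\bV)(1)\simeq\mathrm{Sym}^2\bV.
\]
This sheaf is geometrically irreducible, and its monodromy at each cusp is regular unipotent.

Over $Y_\bQ$, let $H$ be the first relative de Rham homology, with its Gauss--Manin connection $\nabla$. Put $\omega=\Fil^0H$, so that $H/\omega$ is the Lie algebra. The de Rham counterpart of $\bS$ is $\cS=\End^0(H)$. Here $\Fil^{-1}\cS$ consists of the endomorphisms that preserve $\omega$, and $\Fil^0\cS=\Hom(H/\omega,\omega)$. Let $\epsilon:\Fil^{-1}\cS\to\cO_Y$ be the eigenvalue on $H/\omega$. Its kernel is $\Fil^0\cS$. By the Kodaira--Spencer isomorphism, the $\cO_Y$-linear map
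\begin{equation}\label{eq:KS}
\kappa:=\epsilon\circ\nabla:\Fil^0\cS\longrightarrow\Omega^1_Y
\end{equation}
is bijective.

\subsection{De Rham local systems}

We use the following results from \cite[Thm.~3.9]{LZ}, \cite[Thm.~1.1 and \S4.1]{DLLZ} and \cite[Thm.~1.10]{Sch}.

\begin{thm}[Scholze, Liu--Zhu, Diao--Lan--Liu--Zhu]\label{thm:RH}
Let $X$ be a smooth connected rigid analytic variety over a finite extension $\kk$ of $\bQ_p$, and let $\mathbb{L}$ be a $p$-adic \'etale local system on $X$.
\begin{enumerate}
\item If the stalk of $\mathbb{L}$ at one classical point is de Rham, then $\mathbb{L}$ is de Rham. On de Rham local systems, $\DdR$ is a tensor functor to filtered vector bundles with a connection satisfying Griffiths transversality, and it commutes with pullback.
\item If $X$ and $\mathbb{L}$ are algebraic and $\mathbb{L}$ is de Rham, then $\DdR(\mathbb{L})$ is canonically algebraic, together with its connection and filtration. Moreover $\dim H^0_{\rm dR}(X,\DdR(\mathbb{L}))=\dim H^0(X_{\bar\kk},\mathbb{L})$.
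\item On $Y_\kk$ we have $\DdR(\bV)=H$, and hence $\DdR(\bS)=\cS$.
\end{enumerate}
\end{thm}

Checking on fibres, we see that $\DdR$ takes exact sequences of de Rham local systems to exact sequences that are strict for the filtrations.

Let $u$ be a unit on $X$. Consider the extension of $\bQ_p$ by $\bQ_p(1)$ given by its Kummer class, with local basis $e_0,e_1$ defined by a system $u^\flat$ of $p$-power roots of $u$. The unique lift of $1$ to $\Fil^0\DdR$ is $b=e_0-\mathbf{t}^{-1}\log([u^\flat]/u)\,e_1$, where $\mathbf{t}$ is Fontaine's period. Identifying $\DdR(\bQ_p(1))$ with $\cO_X$, we get
\begin{equation}\label{eq:kummer}
\nabla b=d\log u.
\end{equation}
This formula extends to $\bQ_p$-linear combinations of Kummer classes.

\subsection{CM points}\label{sec:CM}

A \emph{CM datum} consists of a number field $F_0$, a nonempty finite reduced subscheme $\Sigma\subset Y_{F_0}$, and a $G_{F_0}$-equivariant family of nonzero trace zero endomorphisms $\phi_P\in\End(A_P)$, for $P\in\Sigma(\overline\bQ)$. We specify $\phi_P$ by its eigenvalue $r_P$ on the Lie algebra, so equivariance means that $P\mapsto r_P$ is defined over $F_0$.

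Let $\lambda_0=(1+3\sqrt{-7})/2$. It is a root of $\lambda^2-\lambda+16$, so $j(\lambda_0)=-3375$ and $A_{\lambda_0}$ has CM by the integers of $\bQ(\sqrt{-7})$. We shall use three CM data:
\begin{itemize}
\item[(I)] $F_0=\bQ$, $\Sigma=\{\lambda_0,\bar\lambda_0\}$, and $r_P=(2P-1)/3$;
\item[(II)] $F_0=\bQ(\sqrt{-7})$, $\Sigma=\{\lambda_0\}$, and $r_P=\sqrt{-7}$;
\item[(III)] $F_0=K$ has class number one, $\Sigma=j^{-1}(j_K)$, and $r_P=\sqrt D$.
\end{itemize}

\subsection{$G$-functions}

A \emph{$G$-function} is a power series over a number field with three properties. It satisfies a nonzero linear differential equation with polynomial coefficients, it has positive radius of convergence at each archimedean place, and the common denominator of its first $n$ coefficients grows at most geometrically. We need the following form of \cite[Ch.~VII, Thm.~5.2]{And}, which goes back to \cite{Bom}.

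\begin{thm}[Bombieri, Andr\'e]\label{thm:G}
Let $\mathbf{y}(s)$ be a vector of $G$-functions over a number field $L$ satisfying $\mathbf{y}'=\mathbf{A}\mathbf{y}$, where $\mathbf{A}$ is a matrix over $L(s)$. Let $\delta\geq1$. The height is bounded on the set of $\beta\in L^\times$, other than the poles of $\mathbf{A}$, for which there is a homogeneous polynomial $Q$ over $L$ of degree $\delta$ such that:
\begin{enumerate}
\item $Q(\mathbf{y}(\beta))=0$ in $L_w$ for every place $w$ at which $|\beta|_w$ is less than both $1$ and the radius of convergence of $\mathbf{y}$;
\item $Q$ is not the specialization at $s=\beta$ of a homogeneous relation over $L[s]$ among the entries of $\mathbf{y}$.
\end{enumerate}
\end{thm}

\section{A reciprocity law for weights}

The goal of this section is Theorem~\ref{thm:rec}. Fix a CM datum and put $U=Y_{F_0}\smallsetminus\Sigma$. Choose a multiple $M$ of $2p$ such that the closure of $\Sigma\cup\{0,1,\infty\}$ in $\bP^1$ is \'etale over $\cO_{F_0}[1/M]$, and let $\cU$ be the complement of that closure.

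\subsection{Classes with CM residues}

\begin{prop}\label{prop:xi}
There is a class $\xi\in H^1(\cU,\bS)$ whose residue at each $P\in\Sigma(\overline\bQ)$ is $\phi_P\in\bS_P(-1)$. The corresponding extension
\[
0\longrightarrow\bS\longrightarrow\bE\longrightarrow\bQ_p\longrightarrow0
\]
satisfies $H^0(U_{\overline\bQ},\bE)=0$, and it is de Rham at every place of $F_0$ above $p$.
\end{prop}

\begin{proof}
Put $\bar U=U_{\overline\bQ}$ and $n=\#\Sigma(\overline\bQ)$. By irreducibility, $H^0(\bar U,\bS)=H^2_c(\bar U,\bS)=0$. As $\bar U$ is affine of Euler characteristic $-1-n$, the space $H^1(\bar U,\bS)$ has dimension $3+3n$. Consider the restriction to the inertia groups at the punctures,
\[
H^1(\bar U,\bS)\longrightarrow\bigoplus_{P\in\Sigma(\overline\bQ)}\bS_P(-1)\ \oplus\bigoplus_{P\in\{0,1,\infty\}}H^1(I_P,\bS).
\]
Its cokernel embeds in $H^2_c(\bar U,\bS)=0$. Each cusp contributes a line, so the target also has dimension $3+3n$, and the map is bijective. The preimage of $((\phi_P)_P,0)$ is nonzero and $G_{F_0}$-invariant.

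Let $\pi:\cU\to\Spec\cO_{F_0}[1/M]$ be the structure map. By Abhyankar's lemma, $\bS$ is tame along the boundary. So the sheaves $R^i\pi_*\bS$ are lisse and commute with base change. Since $\pi_*\bS=0$, the Leray spectral sequence gives $H^1(\cU,\bS)=H^1(\bar U,\bS)^{G_{F_0}}$. This defines $\xi$. It is geometrically nonzero, so $H^0(\bar U,\bE)=0$.

Choose $y\in U(F_0)$. The relative cohomology $H^1(\bar U,y;\bS)$ is the space of $1$-cocycles on $\pi_1(\bar U,y)$ with values in $\bS_y$. The stalk $\bE_y$ embeds equivariantly in it by $e\mapsto(\sigma\mapsto\sigma e-e)$. In turn, $H^1(\bar U,y;\bS)$ is a direct summand of $H^3(A^2_{\bar U},A_y^2;\bQ_p(2))$, where $A^2$ is the fibre square of the Legendre family. That group is a summand of the cohomology of the variety obtained by gluing two copies of $A^2_{\bar U}$ along $A_y^2$, so it is de Rham by \cite{Bei}. We conclude by Theorem~\ref{thm:RH}(1).
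\end{proof}

\subsection{Kummer theory on discs}\label{sec:discs}

Fix a place $v\mid p$ of $F_0$ and a finite extension $\kk$ of $F_{0,v}$, with integers $\cO$. Put
\[
B=\cO[[x]][1/px],\qquad\Lambda(\cO)=1+x\cO[[x]].
\]
The ring $B$ is a localization of a regular local ring, so its Picard group is trivial. Also $B^\times=\kk^\times\times x^\bZ\times\Lambda(\cO)$, and $\Lambda(\cO)$ is a pro-$p$ group. Kummer theory therefore gives
\begin{equation}\label{eq:H1B}
H^1(B,\bQ_p(1))=H^1(\kk,\bQ_p(1))\oplus\bQ_p\cdot x\oplus(\Lambda(\cO)\otimes\bQ).
\end{equation}

\begin{lem}\label{lem:const}
If $\psi:G_\kk\to\bZ_p^\times$ is unramified, then $H^1(B,\bQ_p(\psi))=H^1(\kk,\bQ_p(\psi))$.
\end{lem}

\begin{proof}
Put $\bar B=B\otimes_\kk\bar\kk$, and let $\Lambda'$ be the union of the groups $\Lambda(\cO')$ over the finite extensions of $\kk$. Then
\[
H^1(\bar B,\bZ_p(1))=\bZ_p\oplus\varprojlim_n\Lambda'/\Lambda'^{\,p^n}.
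\]
A sequence $(h_n)$ in $\Lambda'$ with $h_{n+1}\in h_n\Lambda'^{\,p^n}$ converges coefficientwise to some $h\in\Lambda(\cO_{\bC_p})$, and $h/h_n$ is a $p^n$-th power in $\Lambda(\cO_{\bC_p})$. Suppose $h=1$. Then the $p^n$-th root of $h_n$ given by the binomial series has integral coefficients, so $h_n\in\Lambda'^{\,p^n}$. Hence $(h_n)\mapsto\log h$ embeds the inverse limit in $x\bC_p[[x]]$, and this embedding is $\bZ_p$-linear and $G_\kk$-equivariant.

By Tate's theorem \cite{Tat}, $\bC_p(\psi)(-1)$ has no nonzero $G_\kk$-invariants. So $H^1(\bar B,\bZ_p(\psi))$ has none either, and the lemma follows from inflation--restriction.
\end{proof}

Call a puncture $P$ of $U$ \emph{ordinary} if it is a cusp, or if $P\in\Sigma$ and $p$ splits in the CM field of $A_P$. Given such a point, define $x$ by $\lambda-P=p^mx$, or by $1/\lambda=p^mx$ if $P=\infty$. For large $m$ this gives a map $\Spec B\to U$, and over $B$ the sheaf $\bV$ has a subsheaf $\bV^+$ of rank one:
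\begin{itemize}
\item If $P$ is a cusp, take $\kk=F_{0,v}$. The family is a quadratic twist of a Tate curve with parameter $q\in p^\bZ x^2\cO[[x]]^\times$, and $\bV^+$ comes from the roots of unity.
\item If $P\in\Sigma$, take $\kk$ and $m$ so large that the family extends to an ordinary elliptic curve over $\cO[[x]]$. Then $\bV^+$ comes from its formal group.
\end{itemize}
As in \S\ref{sec:no} we obtain a filtration $\bS^1\subset\bS^0\subset\bS$ with
\[
\bS^1\simeq\bQ_p(\psi^{-1})(2),\qquad\epsilon:\bS^0/\bS^1\xrightarrow{\ \sim\ }\bQ_p(1),\qquad\bS/\bS^0\simeq\bQ_p(\psi).
\]
Here $\psi$ is an unramified character of $G_\kk$. It is trivial if $P$ is a cusp, and of infinite order otherwise.

\begin{prop}\label{prop:u}
Let $P$ be an ordinary puncture. The restriction of $\xi$ to $B$ is the image of a class $\xi'\in H^1(B,\bS^0)$. Put $u=\epsilon(\xi')\in H^1(B,\bQ_p(1))$.
\begin{enumerate}
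\item If $P$ is a cusp, then $\xi'$ can be chosen so that $u\in\Lambda(\cO)\otimes\bQ$.
\item If $P\in\Sigma$, then the coefficient of $x$ in the decomposition \eqref{eq:H1B} of $u$ is $r_P$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\bar\xi$ be the image of $\xi$ in $H^1(B,\bQ_p(\psi))$. By Lemma~\ref{lem:const} it lies in $H^1(\kk,\bQ_p(\psi))$. The class $\xi'$ exists if and only if $\bar\xi=0$.

Let $P$ be a cusp, and restrict to $\kk((x))$. The Galois group of this field is an extension of $G_\kk$ by $I=\hat\bZ(1)$. We have $\bS^I=\bS^1$, and $H^1(I,\bS)\simeq\bQ_p(-1)$ has no $G_\kk$-invariants. So the restriction of $\xi$ is inflated from $H^1(\kk,\bS^1)$, and its image in $H^1(\kk((x)),\bS/\bS^1)$ is zero. Since inflation is injective, $\bar\xi=0$.

It also follows that the restriction of $u$ to $\kk((x))$ lies in the image of the connecting map from $H^0(\bS/\bS^0)=\bQ_p$. We may change $\xi'$ by the image of this same group, so we can arrange that $u$ restricts to zero. The kernel of the restriction of \eqref{eq:H1B} to $\kk((x))$ is $\Lambda(\cO)\otimes\bQ$. This proves (1).

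Now let $P\in\Sigma$. Evaluating at a $\kk$-point of the disc and using Proposition~\ref{prop:xi}, we see that $\bar\xi$ is a de Rham class. For nontrivial unramified $\psi$ we have $H^1_g(\kk,\bQ_p(\psi))=0$ by \cite[\S3]{BK}, so $\bar\xi=0$. The residue of $\xi'$ at $x=0$ is $\phi_P$. Its eigenvalue on $\bV^+$ equals its eigenvalue $r_P$ on the Lie algebra, because the formal group has height one. This proves (2).
\end{proof}

At each cusp we choose $\xi'$ as in (1) and define
\[
g:=\log u\in x\,F_{0,v}[[x]].
\]
This series converges for $|x|<1$. We call these three discs the \emph{cuspidal discs} at $v$, and we regard $g$ as a function of $\lambda$ on their union. An embedding $\iota:F_0\hookrightarrow\Qpb$ determines a place $v$, and we write $g_\iota$ for the image under $\iota$ of the corresponding function.

\subsection{A differential equation}

Put $\theta=q\,d/dq$. For a meromorphic section of $\cS\otimes\Omega^1$ at $P\in\Sigma$, let $\mathrm{Res}_P\in\cS_P$ denote its residue in a horizontal trivialization of $\cS$ near $P$. Exact forms have residue zero.

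\begin{thm}\label{thm:ode}
There is a nonzero algebraic section $\eta$ of $\Fil^0\cS\otimes\Omega^1$ on $U_{F_{0,v}}$ such that the quadratic differential $\Phi=-(\kappa\otimes1)(\eta)$ satisfies
\begin{equation}\label{eq:ode}
\Phi=\theta^2g\cdot(dq/q)^2
\end{equation}
on each cuspidal disc. If $P\in\Sigma$ is ordinary, then $\eta$ has a pole of order at most two at $P$, and $\mathrm{Res}_P\,\eta=\phi_P$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:RH} there is a strict exact sequence of algebraic bundles
\[
0\longrightarrow\cS\longrightarrow\DdR(\bE)\longrightarrow\cO_U\longrightarrow0.
\]
Since $U$ is affine, $1$ lifts to a section $e_0$ of $\Fil^0\DdR(\bE)$. By Griffiths transversality, $\nabla e_0\in\Fil^{-1}\cS\otimes\Omega^1$. By \eqref{eq:KS}, the section $e=e_0-\kappa^{-1}\epsilon(\nabla e_0)$ is the only lift of $1$ to $\Fil^0$ with $\nabla e\in\Fil^0\cS\otimes\Omega^1$. This uniqueness also holds on any analytic open subset. Put $\eta=\nabla e$. If $\eta=0$, then $H^0(U_{\overline\bQ},\bE)\neq0$ by Theorem~\ref{thm:RH}(2), contrary to Proposition~\ref{prop:xi}.

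Let $P$ be an ordinary puncture, and work on the rigid analytic disc $0<|x|<1$. The line bundle $H^+=\DdR(\bV^+)$ has $\Fil^0H^+=0$, so $H=H^+\oplus\omega$. Let $\mathsf{h}$ be the section of $\cS$ acting by $1$ on $H^+$ and by $-1$ on $\omega$. The bundle $\DdR(\bS^0)$ consists of the endomorphisms that preserve $H^+$. Its $\Fil^0$ is zero, its $\Fil^{-1}$ is spanned by $\mathsf{h}$, and $\epsilon(\mathsf{h})=1$.

Let $\bE'$ be a de Rham extension of $\bQ_p$ by $\bS^0$ whose pushout along $\epsilon$ has class $u'\in H^1(B,\bQ_p(1))$. Then $1$ has a unique lift $b'\in\Fil^0\DdR(\bE')$, and $\nabla b'\in\mathsf{h}\otimes\Omega^1$ by transversality. Applying $\epsilon$ and using \eqref{eq:kummer}, we find
\begin{equation}\label{eq:b}
\nabla b'=\mathsf{h}\otimes d\log u'.
\end{equation}
We apply this to the subsheaf of $\bE$ defined by $\xi'$. It gives a lift $b\in\Fil^0\DdR(\bE)$ of $1$ with $\nabla b=\mathsf{h}\otimes d\log u$. By uniqueness,
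\begin{equation}\label{eq:eta}
e=b-\kappa^{-1}(d\log u),\qquad\eta=\mathsf{h}\otimes d\log u-\nabla\kappa^{-1}(d\log u).
\end{equation}

Let $P$ be a cusp. Then $\bS$ itself is an extension of $\bQ_p$ by $\bS^0$, and its pushout class is a nonzero multiple of $q$. By \eqref{eq:b} there is a generator $a$ of $\Fil^0\cS$ with $\nabla a=\mathsf{h}\otimes dq/q$. Thus $\kappa(a)=dq/q$ and $\kappa^{-1}(d\log u)=\theta g\cdot a$. Now \eqref{eq:eta} gives $\eta=-\theta^2g\cdot a\otimes dq/q$, which is \eqref{eq:ode}.

Let $P\in\Sigma$. Then $\bV^+$ and $\mathsf{h}$ extend across $x=0$. By Proposition~\ref{prop:u}, the form $d\log u$ has a simple pole there with residue $r_P$. By \eqref{eq:eta}, the pole of $\eta$ has order at most two and residue $r_P\mathsf{h}(P)$. This residue is $\phi_P$, because $\phi_P$ has trace zero, preserves $H^+$ and $\omega$, and acts by $r_P$ on $H/\omega$.
\end{proof}

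In particular, $g\neq0$ on each cuspidal disc.

\subsection{Class number one}

\begin{prop}\label{prop:explicit}
The form $f_K$ described in the Introduction exists and is unique. For the datum {\rm(III)} there is a constant $c_K\in\bQ^\times$ such that, if $p$ splits in $K$, then
\[
g=c_K\sqrt D\sum_{n\geq1}\frac{a_n}{n^2}q^n
\]
on every cuspidal disc at every place $v\mid p$.
\end{prop}

\begin{proof}
Take $p$ split in $K$. By Theorem~\ref{thm:ode}, the section $\eta$ has two properties. First, $\Phi$ has at most simple poles at the cusps. Second, $\eta$ has at most a double pole at each $P\in\Sigma$, with residue $\phi_P$.

These properties determine $\eta$. Indeed, let $a$ generate $\Fil^0\cS$ near $P$. The residue of $(c_2x^{-2}+c_1x^{-1}+\cdots)\,a\otimes dx$ is $c_1a(P)+c_2(\nabla_{d/dx}a)(P)$, and these two vectors are independent by \eqref{eq:KS}. So the difference of two solutions gives a quadratic differential on $\bP^1$ with at most three poles, all simple. Such a differential is zero.

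The element $\phi_P/\sqrt D$ is the trace zero element of $\End(A_P)\otimes\overline\bQ$ that acts by $1$ on the Lie algebra. Hence the linear conditions that determine $\eta/\sqrt D$ are defined over $\bQ$ and do not involve $v$. They are also invariant under the Galois group $S_3$ of the map $j$. This group acts on $\cS$, because it changes $A_\lambda$ only by quadratic twists. Therefore
\[
\Phi=\sqrt D\,f\cdot(dq/q)^2,
\]
where $f\in q\bQ[[q]]$ is a nonzero meromorphic form of weight $4$ and level $1$, independent of $v$. Its poles have order at most two and lie over $j_K$.

Over $\bC$, in a horizontal basis, $\eta$ is a constant multiple of $f(\tau)N_\tau\,d\tau$, where
\[
N_\tau=\begin{pmatrix}\tau&-\tau^2\\1&-\tau\end{pmatrix},\qquad\mathrm{tr}(N_\tau N_{\tau'})=-(\tau-\tau')^2.
\]
The endomorphism $\phi_P$ is diagonal for the Hodge decomposition at $\tau_0$, so it is orthogonal to $N_{\bar\tau_0}$. Thus
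\begin{equation}\label{eq:res}
\mathrm{res}_{\tau_0}\,f(\tau)(\tau-\bar\tau_0)^2d\tau=0.
\end{equation}

If $j_K\in\{0,1728\}$, the bound on the poles forces $f$ to be a multiple of $E_4/(j-j_K)=q+\cdots$. Otherwise $f$ is a combination of $E_4/(j-j_K)$ and $E_4/(j-j_K)^2$. We claim that the second form does not satisfy \eqref{eq:res}. If it did, Ramanujan's differential equations would give
\[
0=\frac1{2\pi i}\Bigl(\frac{E_4'}{E_4}-\frac{j''}{j'}+\frac2{\tau_0-\bar\tau_0}\Bigr)
=\frac16\Bigl(E_2-\frac3{\pi\,\mathrm{Im}\,\tau_0}\Bigr)+\frac{E_6}{3E_4}+\frac{E_4^2}{2E_6}
\]
at $\tau_0$. For these seven fields we may take $q$ real and $\mathrm{Im}\,\tau_0\geq\sqrt7/2$, so that $|q|<1/4000$. Then $E_2>0.99$, both $E_4$ and $E_6$ are positive, and $3/(\pi\,\mathrm{Im}\,\tau_0)<0.73$. All three terms are positive, which proves the claim.

So in every case the conditions on $f$ define a line, and the coefficient $c_K$ of $q$ in $f$ is nonzero. Hence $f=c_Kf_K$. The formula for $g$ follows from \eqref{eq:ode}, since $\theta$ is injective on $x\kk[[x]]$.
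\end{proof}

\subsection{The reciprocity law}

\begin{defn}
Let $L\supset F_0$ be a number field. A point $\lambda\in U(L)$ is \emph{admissible} if:
\begin{itemize}
\item at each finite place $w\nmid M$, it does not reduce into $\Sigma$;
\item at each $w\mid M$, we have $|j(\lambda)|_w>1$;
\item at each $w\mid p$, it lies in a cuspidal disc.
\end{itemize}
\end{defn}

\begin{thm}\label{thm:rec}
Let $\lambda\in U(L)$ be admissible, and let $c$ be a deformation of $\rho_{A_\lambda}$ over $L$, of weight $(k_\iota)$. Then
\[
\sum_{\iota:L\hookrightarrow\Qpb}k_\iota\,g_\iota(\iota\lambda)=0.
\]
\end{thm}

\begin{proof}
Let $\xi(\lambda)\in H^1(L,W(1))$ be the pullback of $\xi$, and let $w\nmid p$ be a finite place. If $w\mid M$, or if $\lambda$ reduces to a cusp, then $j(\lambda)$ is not integral at $w$. Otherwise $\lambda$ extends to a point of $\cU(\cO_{L_w})$, so $A_\lambda$ has good reduction and $\xi(\lambda)$ is unramified. In both cases $\xi(\lambda)$ vanishes at $w$, by Lemma~\ref{lem:away}. The global reciprocity law for the trace pairing thus gives
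\[
\sum_{w\mid p}\mathrm{inv}_w(c\cup\xi(\lambda))=0.
\]

Let $w\mid p$. The class $c$ comes from $W^0$, with image $\delta_w$ under $\epsilon$. By Proposition~\ref{prop:u}, the class $\xi(\lambda)$ comes from $W^0(1)$, with image $u(\lambda)\in\cO_{L_w}^\times\otimes\bQ$. The trace pairing on $W^0$ equals $2\,\epsilon\otimes\epsilon$. So, up to a sign independent of $w$,
\[
\mathrm{inv}_w(c\cup\xi(\lambda))=2\,\delta_w(u(\lambda))=2\sum_{\iota\mid w}k_\iota\,g_\iota(\iota\lambda).
\]
Summing over $w$ gives the theorem.
\end{proof}

\section{Main results}

It remains to show that the relation in Theorem~\ref{thm:rec} fails for the weights we want to exclude. We do this by studying $g$ as a complex function.

\subsection{Monodromy}

Let $T$ be either $U(\bC)$ or the complex $j$-line with $0$, $1728$ and $j_K$ removed. The period ratio $\tau$ is a multivalued local coordinate on $T$, with monodromy in $\mathbf{PSL}_2(\bZ)$.

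\begin{lem}\label{lem:mon}
Let $\Phi\neq0$ be a holomorphic quadratic differential on $T$. Fix a branch of $\tau$ at a point, and let $g$ be a germ there with $(d^2g/d\tau^2)\,d\tau^2=\Phi$. Then $g$ continues analytically along every path in $T$. A loop that fixes $g$ acts on $\tau$ by a translation.
\end{lem}

\begin{proof}
The first claim follows by integrating twice. Suppose that a loop fixes $g$ and takes $\tau$ to $\tau^*=(a\tau+b)/(c\tau+d)$. Then
\[
\Phi=\frac{d^2g}{d\tau^{*2}}\,d\tau^{*2}=\Bigl(\frac{d^2g}{d\tau^2}+\frac{2c}{c\tau+d}\,\frac{dg}{d\tau}\Bigr)d\tau^2.
\]
So $c\cdot dg/d\tau=0$. As $g$ is not constant, $c=0$.
\end{proof}

\subsection{Parallel weights}

\begin{proof}[Proof of Theorem~\ref{A}]
By Theorem~\ref{thm:rec}, it is enough to find a CM datum with $F_0\subset F$ and infinitely many admissible $\lambda\in U(F)$ such that
\begin{equation}\label{eq:nonzero}
\sum_{\iota:F\hookrightarrow\Qpb}g_\iota(\iota\lambda)\neq0.
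\end{equation}
We take $M=42p$, and use only the cuspidal disc at $\lambda=0$.

\emph{Case 1: $\sqrt{-7}\in F$.} Use the datum (II), and put $\lambda=\lambda_0t/(1+t)$. Then $1/(\lambda-\lambda_0)=-(1+t)/\lambda_0$, and $\lambda_0$ is a unit away from $2$. So there is a power $M_1$ of $M$ such that $\lambda$ is admissible for all nonzero $t\in M_1\cO_F$.

After enlarging $M_1$, the sum in \eqref{eq:nonzero} has the form $\sum_\iota G_\iota(\iota t)$, where the $G_\iota$ are nonzero convergent power series without constant term. The embeddings $\iota$ are linearly independent linear forms on $F\otimes\bQ_p$. The sum is therefore a nonzero analytic function on $M_1\cO_F\otimes\bZ_p$. It is nonzero on a nonempty open set, which contains infinitely many $t\in M_1\cO_F$.

\emph{Case 2: $\sqrt{-7}\notin F$.} Use the datum (I), and put $L=F(\sqrt{-7})$. The function
\[
z(\lambda)=\frac{1-\lambda/\lambda_0}{1-\lambda/\bar\lambda_0}
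\]
is a coordinate on $\bP^1$ over $\cO_L[1/M]$. It takes $\Sigma$ to $\{0,\infty\}$ and the cusp $0$ to $1$, and it identifies $\bP^1(F)$ with the elements of $L$ of norm one to $F$. The group of units of $L$ of norm one has rank
\[
([F:\bQ]-1)-(r_1+r_2-1)=r_2>0.
\]
Choose such a unit $\upsilon$ of infinite order with $\upsilon\equiv1\pmod{4p}$, and define $\lambda_n$ by $z(\lambda_n)=\upsilon^n$. If $n\neq0$ is sufficiently divisible, then $\lambda_n$ is as close to $0$ as we wish at all places dividing $M$. Since $\upsilon$ is a unit, $\lambda_n$ is then admissible.

Fix $\sqrt{-7}\in\Qpb$, and use it to extend each $\iota$ to $L$. Put $w_\iota=\log_p\iota(\upsilon)$, which is nonzero. Let $G(w)\in\Qpb[[w]]$ be the expansion of $g$ in the variable $w=\log z$. When $n$ is $p$-adically small, the sum in \eqref{eq:nonzero} for $\lambda_n$ equals $\Psi(n)$, where
\[
\Psi(s)=\sum_\iota G(w_\iota s).
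\]
A nonzero convergent power series has no zeros in some punctured neighbourhood of $0$. So it suffices to show that $\Psi\neq0$ as a formal power series.

Choose a field isomorphism $\Qpb\simeq\bC$ taking $\lambda_0$ to $(1+3i\sqrt7)/2$. It turns $\Phi$ into a nonzero quadratic differential on $U(\bC)$, rational in $\lambda$. By \eqref{eq:ode}, the series $g$ then converges near $\lambda=0$, and Lemma~\ref{lem:mon} applies to it with $2\pi i\tau=\log q$. Put $\vartheta=4\arcsin(1/8)=0.50\ldots$. A direct computation gives
\[
z(0)=1,\qquad z(1)=(\bar\lambda_0/\lambda_0)^2=e^{i\vartheta},\qquad z(\infty)=\bar\lambda_0/\lambda_0=-e^{i\vartheta/2}.
\]
So the only points of the disc $|w|<1$ that do not map into $U(\bC)$ are $0$ and $i\vartheta$. Hence $G$ is holomorphic for $|w|<\vartheta$, and it extends across every point of the circle $|w|=\vartheta$ other than $i\vartheta$.

It does not extend across $i\vartheta$. If it did, a loop around $\lambda=1$ would fix $g$, and so would act on $\tau$ by a translation. But $\pi_1(Y(\bC))=\Gamma(2)/\{\pm1\}$ is free on the loops around $0$ and $1$, and its translations are the powers of the loop around $0$.

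Let $w_*$ be one of the $w_\iota$ of largest complex absolute value, and put $s_*=i\vartheta/w_*$. Every term $G(w_\iota s)$ is holomorphic for $|s|<|s_*|$. The terms with $w_\iota\neq w_*$ extend across $s_*$. The remaining terms add up to a positive integer multiple of $G(w_*s)$, which does not. Therefore $\Psi\neq0$.
\end{proof}

\subsection{Classical points in families}\label{sec:families}

Let $F$ be imaginary quadratic and $p\geq7$. Suppose that $\bar\rho_E$ is absolutely irreducible. Its two diagonal characters at each $v\mid p$ are distinct, because $F_v$ does not contain $\mu_p$. Let $S$ be any finite set of places containing those above $p\infty$ and those of bad reduction. Let $R$ be the universal ring for nearly ordinary deformations of $\bar\rho_E$ that are unramified outside $S$ and have cyclotomic determinant. The \emph{nearly ordinary deformation space} is $\Spec R[1/p]$.

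At each point of this space, the action of inertia on the stable lines above $p$ gives a character of $(\cO_F\otimes\bZ_p)^\times$. The point has \emph{parallel weight and level $p^m$} if this character is trivial on the elements of norm one that are congruent to $1$ modulo $p^m$. This condition defines a closed subscheme $Z_m$.

We use the following result, stated in the introduction of \cite{AC}.

\begin{thm}[A'Campo]\label{thm:AC}
Let $E$ be an elliptic curve without CM over a CM field $F$. Let $p\geq7$, and assume that $\zeta_p\notin F$ and that the image of $\bar\rho_E$ contains $\mathbf{SL}_2(\bF_p)$. Then every de Rham extension of $V_pE$ by itself splits.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{B}]
The curves $A_\lambda$ constructed for Theorem~\ref{A} have non-integral $j$-invariant, so they do not have CM. We first check that all but finitely many of them satisfy the condition on the image of $\bar\rho_E$.

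Put $F'=F(\mu_p,\sqrt{-7})$. The projective mod $p$ representation of the Legendre family defines a geometrically connected \'etale cover $\tilde Y\to Y_{F'}$ with group $\mathbf{PSL}_2(\bF_p)$. If the image of $G_{F'}$ at $\lambda$ is a proper subgroup $\Gamma$, then $\lambda$ lifts to an $F'$-point of $\tilde Y/\Gamma$. The index of $\Gamma$ is at least three, so the function $1/(\lambda-\lambda_0)$ has at least three distinct poles on that curve. At our points this function is integral away from $M$. By Siegel's theorem there are only finitely many such points for each $\Gamma$. A subgroup of $\mathbf{SL}_2(\bF_p)$ that surjects onto $\mathbf{PSL}_2(\bF_p)$ is the whole group, so the claim follows.

Let $E$ be one of the remaining curves. The tangent space of $\Spec R[1/p]$ at $\rho_E$ consists of deformations in the sense of \S\ref{sec:no}. By Lemma~\ref{lem:wt0} and Theorem~\ref{thm:AC}, the weight map is injective on it. By Theorem~\ref{A}, the image of this map meets the line of parallel weights only in $0$. So the tangent space has dimension at most one, and the tangent space of $Z_m$ at $\rho_E$ is zero.

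An irreducible component through $\rho_E$ therefore has dimension at most one. If it is a curve, it is not contained in $Z_m$. In either case it meets $Z_m$ in a finite set.
\end{proof}

\subsection{Rational weights}

Let $K$ have class number one. Put $\varpi=E_4^{1/4}\in1+t\bQ[[t]]$, where $q=q(t)$.

\begin{lem}\label{lem:Gfn}
The series $\varpi$ and $\varpi\gamma$ are $G$-functions.
\end{lem}

\begin{proof}
Both converge near $t=0$. We have $q(t)\in t\bZ[[t]]$, and the coefficients of $f_K$ have bounded denominators. So the common denominator of the first $n$ coefficients of either series divides $C^n\,\mathrm{lcm}(1,\dots,n)^2$ for some integer $C$.

Put $\ell=\log q$. Since $\varpi={}_2F_1(\tfrac1{12},\tfrac5{12};1;1728/j)$, the functions $\varpi$ and $\varpi\ell$ satisfy a linear differential equation over $\bQ(t)$. Both $f_K/\varpi^4$ and $\varpi^2\,d\ell/dt$ are algebraic functions of $t$. Hence $f_K\,d\ell=\varpi^2h\,dt$ with $h$ algebraic. For suitable primitives we have $\gamma=\ell\int f_K\,d\ell-\int\ell f_K\,d\ell$, and so
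\[
\varpi\gamma=(\varpi\ell)\int\varpi^2h\,dt-\varpi\int\varpi\cdot(\varpi\ell)\,h\,dt.
\]
The functions that satisfy a linear differential equation over $\bC(t)$ form a ring. This ring contains the algebraic functions and is closed under taking primitives. It therefore contains $\varpi\gamma$.
\end{proof}

\begin{lem}\label{lem:indep}
Let $\alpha_1,\dots,\alpha_d\in\bC$ be the distinct conjugates of a nonzero algebraic number. The series $\gamma_i(s)=\gamma(\alpha_is)$ are algebraically independent over $\bC(s)$.
\end{lem}

\begin{proof}
Let $\Theta\subset\bQ^\times$ be the set of finite values of $t$ at which $j_K+1/t\in\{0,1728\}$. It has one or two elements, and $T=\bC^\times\smallsetminus\Theta$ is the $j$-line with $0$, $1728$ and $j_K$ removed. A rational ratio of two conjugates is $\pm1$. Since $j_K\neq864$, no two elements of $\Theta$ have ratio $-1$. So the sets $\alpha_i^{-1}\Theta$ are pairwise disjoint.

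Let $\Pi$ be the fundamental group of the complement of their union in $\bC^\times$, based near $0$. Let $N_i\subset\Pi$ be the normal closure of a loop around one point of $\alpha_i^{-1}\Theta$. For $i'\neq i$, the group $N_i$ fixes every branch of $\gamma_{i'}$.

Under $s\mapsto\alpha_is$, the group $\Pi$ surjects onto $\pi_1(T)$, and hence onto $\mathbf{PSL}_2(\bZ)$. The image of $N_i$ is a normal subgroup containing an elliptic element, so it is Zariski dense in $\mathbf{PGL}_2$. In particular, none of its subgroups of finite index consists of translations. By Lemma~\ref{lem:mon}, the orbit $N_i\gamma_i$ is infinite.

A polynomial over $\bC(s)$ that vanishes at $(\gamma_1,\dots,\gamma_d)$ therefore vanishes on the product of the infinite sets $N_i\gamma_i$. So it is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Use the datum (III), and let $M_0$ be a high power of $M$. Given a nonzero $t\in M_0\cO_F$, choose $\lambda$ with $j(\lambda)=j_K+1/t$, and put $L=F(\lambda)$. At the places dividing $M$, the point $\lambda$ is close to a cusp. At any other finite place it does not reduce into $\Sigma$, because $j(\lambda)-j_K=1/t$ does not reduce to zero. So $\lambda$ is admissible. We restrict the deformation to $L$ and apply Theorem~\ref{thm:rec} and Proposition~\ref{prop:explicit}. Dividing by $c_K[L:F]$ gives \eqref{eq:main}.

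Since $\gamma=t+\cdots$, we may choose $M_0$ so that $\gamma$ is injective on the disc $|t|_p\leq|M_0|_p$. If $F=K$ and the weight is parallel and nonzero, then \eqref{eq:main} gives $\gamma(t)=\gamma(\bar t)$. Hence $t=\bar t$, which proves (1).

For (2), let $\tilde F$ be the Galois closure of $F$, and fix $\iota_0:\tilde F\hookrightarrow\Qpb$. Let $\sigma$ run over the $d$ embeddings of $F$ in $\tilde F$. The numbers $\iota(\sqrt D)$ in \eqref{eq:main} agree up to sign. So it suffices to show that, for large $n$, the $d$ numbers $\gamma(\iota_0\sigma(\alpha)p^n)$ are linearly independent over $\bQ$.

By Lemma~\ref{lem:Gfn}, the series
\[
y_\sigma(s)=\gamma(\sigma(\alpha)s)\prod_{\sigma'}\varpi(\sigma'(\alpha)s)\in\tilde F[[s]]
\]
are $G$-functions. Appending enough of their derivatives gives a vector $\mathbf{y}$, of some length $\mu$, to which Theorem~\ref{thm:G} applies. Let $Z\subset\mathbf{A}^1\times\bP^{\mu-1}$ be the variety defined by all homogeneous relations over $\tilde F[s]$ among the entries of $\mathbf{y}$.

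By Lemma~\ref{lem:indep}, the rational map $Z\dashrightarrow\mathbf{A}^1\times\bP^{d-1}$ given by $s$ and the $y_\sigma$ is dominant. Its image thus contains a dense open set. So for all but finitely many $\beta$, the fibre of $Z$ over $s=\beta$ has dense image in $\bP^{d-1}$. For such $\beta$, every nonzero homogeneous polynomial in the variables $X_\sigma$ corresponding to the $y_\sigma$ satisfies condition (2) of Theorem~\ref{thm:G}.

Now let $\beta=p^n$ with $n$ large, and suppose that $\sum_\sigma m_\sigma\gamma(\iota_0\sigma(\alpha)\beta)=0$ with $m_\sigma\in\bQ$ not all zero. The places with $|\beta|_w<1$ are those above $p$. Each is induced by $\iota_0\nu$ for some $\nu\in\mathrm{Gal}(\tilde F/\bQ)$. Since $\gamma$ and $\varpi$ have rational coefficients, the value of $y_\sigma(\beta)$ under $\iota_0\nu$ equals the value of $y_{\nu\sigma}(\beta)$ under $\iota_0$. Hence the nonzero polynomial
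\[
Q=\prod_{\nu\in\mathrm{Gal}(\tilde F/\bQ)}\ \sum_\sigma m_{\nu\sigma}X_\sigma
\]
satisfies condition (1) of Theorem~\ref{thm:G} as well. Its degree is $[\tilde F:\bQ]$, which does not depend on $n$ or on the $m_\sigma$. That theorem bounds the height of $p^n$, and hence bounds $n$. This proves (2).
\end{proof}

\begin{rem}
It would be interesting to exclude all rational directions over every field that is not totally real. Theorem~\ref{thm:G} applies to the points $t=\alpha p^n$ because their $p$-adic proximity to the cusp is proportional to their height. For the points $\lambda_n$ in the proof of Theorem~\ref{A}, the proximity is only logarithmic in the height, so a different Diophantine input would be needed.
\end{rem}

\end{document}
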